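\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Ms}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\trop}{\mathrm{trop}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\age}{age}

\title{Birational symmetries of moduli spaces of curves}
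\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_{g,n}$ be the moduli space of smooth complex $n$-marked curves of genus $g$. We show that its group of birational automorphisms is $S_n$ for all but finitely many pairs $(g,n)$ with $g\geq 3$. This includes all pairs with $g\geq 53$, and all pairs with $g\geq 22$ and $n\geq 1$. In particular, $M_g$ has no nontrivial birational automorphisms for $g\geq 53$, which answers a question of Farkas in large genus. More generally, for all but finitely many $(h,m)$ with $h\geq 3$, every dominant rational map $M_{g,n}\rat M_{h,m}$ is forgetful. Together with Kannan's computation of the automorphisms of the tropical moduli space, this shows that the function field of $M_{g,n}$ has exactly the same symmetries as $M_{g,n}^{\trop}$ in this range.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

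The symmetries of moduli spaces of curves are known in several categories. Royden \cite{Ro} determined the automorphisms of Teichm\"uller space. The automorphisms of the Deligne--Mumford compactifications $\Mb_{g,n}$ were found by Gibney, Keel, and Morrison \cite{GKM}, Bruno and Mella \cite{BM}, and Massarenti \cite{Ma}. Those of the tropical moduli spaces were found by Abreu and Pacini \cite{AP} and Kannan \cite{Ka}. Outside of a few small cases, the only symmetries of the moduli space are the permutations of the markings.

These results do not control birational maps, which could exchange a divisor of smooth curves with a divisor of singular ones. Farkas \cite[\S4]{Fa1} asked whether $M_g$ has any nontrivial birational automorphisms. In this paper we compute the group $\Bir(M_{g,n})=\Aut(\C(M_{g,n})/\C)$ for all but finitely many pairs $(g,n)$ with $g\geq 3$. We work over $\C$, and $S_0$ denotes the trivial group.

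\begin{thm}\label{Main}
Let $g\geq 3$ and $n\geq 0$, and suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $g\geq 53$;
\item $g\geq 22$ and $n\geq 1$;
\item $n$ is sufficiently large in terms of $g$.
\end{enumerate}
Then $\Bir(M_{g,n})=S_n$.
\end{thm}

We also classify the dominant maps between different moduli spaces. Call a map $M_{g,n}\rat M_{h,m}$ \emph{forgetful} if $g=h$ and it has the form $(C,x_1,\ldots,x_n)\mapsto (C,x_{i_1},\ldots,x_{i_m})$ for distinct indices $i_1,\ldots,i_m$.

\begin{thm}\label{Dominant}
For all but finitely many pairs $(h,m)$ with $h\geq 3$ and $m\geq 0$, the following holds. For any $(g,n)$ with $2g-2+n>0$, every dominant rational map $M_{g,n}\rat M_{h,m}$ is forgetful.
\end{thm}

Some exceptions are necessary, since $M_g$ is rational for $g\leq 6$. The restriction to genus at least three is also necessary. In genus two, applying the hyperelliptic involution to just one of $n\geq 2$ markings gives a birational automorphism which is not a permutation. We do not determine the exact set of exceptions. In particular, we do not know that $\Bir(M_g)$ is trivial throughout the range $22\leq g\leq 52$.

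Theorem \ref{Dominant} and Theorem \ref{Level} below use the recent theorem of Bakker and Grushevsky \cite{BG} that the slope of $\Mb_g$ tends to zero. Theorem \ref{Main} is independent of their work.

\subsection{Tropical moduli spaces and the function field}
Abramovich, Caporaso, and Payne \cite{ACP} identify $M_{g,n}^{\trop}$ with the cone complex of valuations on $\C(M_{g,n})$ which are monomial along the boundary of the stack $\Ms_{g,n}$. Its link $\Delta_{g,n}$ is the dual complex of that boundary. This set of valuations is defined using a particular compactification, but it turns out to depend only on the field.

\begin{cor}
For $(g,n)$ as in Theorem \ref{Main}, every $\C$-automorphism of $\C(M_{g,n})$ preserves $M_{g,n}^{\trop}$, and restriction gives an isomorphism
\[\Aut(\C(M_{g,n})/\C)\cong \Aut(\Delta_{g,n}).\]
\end{cor}
\begin{proof}
Permutations of the markings preserve $M_{g,n}^{\trop}$, and the resulting map $S_n\to\Aut(\Delta_{g,n})$ is an isomorphism by \cite[Theorem 1.1]{Ka}. Now apply Theorem \ref{Main}.
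\end{proof}

\subsection{Connection with abelian varieties and level structures}
The closest precedent for Theorem \ref{Main} is Freitag's theorem \cite{Fr} that the moduli space $A_g$ of principally polarized abelian varieties has no nontrivial birational automorphisms for large $g$; see also Weissauer \cite{We}. There the boundary divisor can be recognized because, unlike the divisors in the interior, it is not of general type. This test is unavailable for $M_g$, as the divisor of irreducible nodal curves is itself of general type when $g$ is large. We instead exploit the fact that divisor classes lie in a lattice in which the canonical class has small coordinates.

The same idea applies to the moduli space $M_g[\ell]$ of curves with a symplectic level $\ell$ structure.

\begin{thm}\label{Level}
There is a constant $g_0$ such that $\Bir(M_g[\ell])=\mathrm{Sp}_{2g}(\Z/\ell)$ for all $g\geq g_0$ and all $\ell\geq 2$ not divisible by $4$.
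\end{thm}

\subsection{Outline of the paper}
Section \ref{Background} collects facts about divisors and defines their weight. Section \ref{Unmarked} proves Theorem \ref{Main} for $n=0$. We show that a nontrivial birational automorphism would act on a lattice of rank two as a reflection fixing $13\lambda-2\delta_0$. This would force every effective divisor to have slope at least $156/25$, which is false for $g\geq 53$.

The markings are handled by the following result, proved in Section \ref{FactorSection}. It is essential here that $L$ has integer coefficients.

\begin{thm}\label{Factor}
Let $g\geq 3$, and let $f:M_{g,n}\rat Y$ be a dominant rational map to a smooth projective variety. Let $L$ be a divisor on $Y$ such that $K_Y-L$ is big. If $s,s'$ are nonzero sections of $kL$ for some $k\geq 1$, then $(s/s')\circ f$ lies in the subfield $\C(M_g)\subseteq\C(M_{g,n})$.
\end{thm}

In Section \ref{Calculations} we construct such divisors $L$ on smooth models of $M_{h,m}$. For $m=0$ this rests on the following theorem, in which $M_h^\circ\subset M_h$ is the locus of smooth curves with no nontrivial automorphisms and $\lambda$ is the Hodge class.

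\begin{thm}\label{Boundary}
For every integer $c\geq 1$ there is an integer $h(c)$ with the following property. Let $h\geq h(c)$, and let $p:Y\to\Mb_h$ be a projective resolution which is an isomorphism over $M_h^\circ$, such that $B=Y\smallsetminus M_h^\circ$ is a divisor. Give $B$ its reduced structure. Then $K_Y-cB-3p^*\lambda$ is big.
\end{thm}

Section \ref{Finish} combines these results to prove Theorems \ref{Main}, \ref{Dominant}, and \ref{Level}.

\section{Divisors on $M_g$ and the definition of weight}\label{Background}

\subsection{Conventions and standard facts}
Divisors have integer coefficients unless we call them $\Q$-divisors. We write $D\leq D'$ if $D'-D$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. A \emph{model} of a variety is a smooth projective variety birational to it.

A rational map $f$ from a smooth variety to a projective variety is defined outside of codimension two, so line bundles and their sections can be pulled back along it. If $f$ is dominant, then $f^*$ preserves the relation $\leq$.

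Let $D_0,\ldots,D_{\lfloor g/2\rfloor}$ be the boundary divisors of $\Mb_g$, let $\delta_i$ be their classes on the stack $\Ms_g$, and put $\delta=\sum\delta_i$. All other prime divisors of $\Mb_g$ are called \emph{interior}. We use the following facts.

\begin{enumerate}[(F1)]
\item For $g\geq 3$, the group $\Pic(\Ms_{g,n})$ is freely generated by $\lambda$, the classes $\psi_i$, and the boundary classes \cite{AC}.
\item The canonical class of $\Ms_g$ is $K=13\lambda-2\delta$. For $g\geq 4$, the only divisor in $\Mb_g$ consisting of curves with nontrivial automorphisms is $D_1$, the coarse space has canonical class $K-\delta_1$, and pluricanonical forms on its smooth locus extend to any resolution \cite{HM}.
\item The class $\lambda$ is semiample and big, and $12\lambda-\delta$ is ample \cite{CH}. The class $\psi$ on $\Ms_{g,1}$, which is the relative dualizing class of the universal curve, is big.
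\item For $g\geq 22$, the variety $M_g$ is of general type \cite{HM,EH,FJP}.
\end{enumerate}

\subsection{Weight}
Let $g\geq 4$. Call a Zariski open subset $V\subseteq M_g^\circ$ \emph{large} if its complement in $M_g$ has codimension at least two. By (F1) and (F2), the set $M_g^\circ$ is large, and $\Pic(V)=\Z\lambda$ for every large $V$.

\begin{defn}
The \emph{weight} of a divisor $D$ on a large open set is the integer $w(D)$ with $D\sim w(D)\lambda$.
\end{defn}

The canonical class has weight $13$. The boundary of the Satake compactification of $M_g$ has codimension two, so a general complete intersection curve of very ample divisors in it lies in a given large set $V$. We call these \emph{test curves}. They sweep out a dense subset of $V$, they meet every prime divisor, and $\lambda$ has positive degree on them. Hence $w$ is a positive multiple of the degree on a test curve, and
\begin{equation}\label{WeightOne}
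w(D)\geq 1\quad\text{for every nonzero effective divisor $D$ on $V$.}
\end{equation}

\begin{lem}\label{Thirteen}
Let $g\geq 22$, and let $f:M_g\rat Y$ be a dominant rational map to a smooth projective variety. Then $w(f^*K_Y)\leq 13$.
\end{lem}
\begin{proof}
Choose a large open set $V$ on which $f$ is defined, and a model $W\supset V$ to which $f$ extends as a morphism. Let $Q$ be the quotient of $\Omega_{W/Y}$ by its torsion. Then $K_W-f^*K_Y=c_1(\Omega_{W/Y})$ is the sum of $c_1(Q)$ and an effective divisor.

Campana and P\u{a}un \cite{CP} prove that if $K_W$ is pseudoeffective, then every torsion-free quotient of $\Omega_W$ has pseudoeffective determinant. This applies by (F4). Thus $K_W-f^*K_Y$ is pseudoeffective, and so has nonnegative degree on test curves.
\end{proof}

\subsection{Maps defined in codimension one}
Let $\T_g$ be Teichm\"uller space and $\Mod_g$ the mapping class group.

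\begin{lem}\label{Extend}
Let $g\geq 6$ and $h\geq 3$.
\begin{enumerate}[(a)]
\item Let $\widetilde V\subseteq\T_g$ be the complement of a closed analytic subset of codimension at least two. Every holomorphic map $\widetilde V\to M_h^\circ$ lifts to $\T_h$, and each lift extends to a holomorphic map $\T_g\to\T_h$.
\item If $V\subseteq M_g^\circ$ is large and $f:V\to M_h^\circ$ is a dominant morphism, then $g=h$ and $f$ is the inclusion.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The set $\widetilde V$ is simply connected, and $\T_h\to M_h$ is a covering map over $M_h^\circ$. This gives the lifts. As $\T_h$ is Stein, it is a closed submanifold of some $\C^N$. The coordinates of a lift extend across the missing set, and the extension takes values in $\T_h$ by continuity.

(b) Apply (a) to the preimage of $V$. The resulting map $\T_g\to\T_h$ is equivariant for a homomorphism $\Mod_g\to\Mod_h$, so it defines a nonconstant holomorphic map of orbifolds $\mathcal M_g\to\mathcal M_h$. Dominance gives $h\leq g$. Antonakoudis, Aramayona, and Souto \cite{AAS} prove that for $g\geq 6$ and $h\leq 2g-2$, such a map exists only if $h=g$, and is then the identity.
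\end{proof}

\section{The group $\Bir(M_g)$}\label{Unmarked}

Throughout this section $g\geq 53$. We prove the unmarked case of Theorem \ref{Main}.

\begin{thm}\label{NoMarks}
The group $\Bir(M_g)$ is trivial.
\end{thm}

\subsection{Divisors on the canonical model}
We need two known constructions of effective divisors.

\begin{lem}\label{Known}
\leavevmode
\begin{enumerate}[(a)]
\item There is an effective $\Q$-divisor on $\Mb_g$ of class $a\lambda-\sum b_i\delta_i$, with $a,b_0>0$, such that
\[\frac a{b_0}<\frac{156}{25},\qquad b_i\geq b_0\ \text{ for all } i,\qquad b_i\geq \frac{3a}2\ \text{ for } i\geq 2.\]
\item There is a class $a'\lambda-\sum b_i'\delta_i$ whose stable base locus has codimension at least two, such that $0<a'<\frac{13}{2}\min_i b_i'$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) We use the classes computed in \cite{EH}. If $g+1$ is composite, a Brill--Noether divisor has class proportional to
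\[(g+3)\lambda-\frac{g+1}{6}\delta_0-\sum_{i\geq 1}i(g-i)\delta_i.\]
Here $a/b_0=6+12/(g+1)\leq 6+2/9<6.24$, and the other inequalities are clear.

If $g+1$ is prime, then $g=2k-2$ with $k\geq 30$. The Petri divisor has, up to scale,
\[a=6k^2+k-6,\quad b_0=k(k-1),\quad b_1=(2k-3)(3k-2),\quad b_2=3(k-2)(4k-3),\]
and the $b_i$ increase with $i$. Here $a/b_0=6+\frac{7k-6}{k(k-1)}\leq 6+\frac{204}{870}<6.24$, and $b_2\geq 3a/2$.

(b) This says that the slope of the moving cone is less than $13/2$. It is less than $6+20/g$, by Farkas \cite{Fa2} for odd $g$ and by van der Geer and Kouvidakis \cite{GK} for even $g$; see \cite[\S1.2]{CFM}.
\end{proof}

The divisor $D_1$ is covered by pencils of plane cubics attached to a fixed curve. On such a pencil $\lambda,\delta_0,\delta_1$ have degrees $1,12,-1$, so $K$ has degree $-9$. Every section of $kK$ therefore vanishes to order at least $9k$ along $\delta_1$. By (F2), the section ring of $K$ agrees in sufficiently divisible degrees with the canonical ring of any model of $M_g$.

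This ring is finitely generated \cite{BCHM}. Let $X$ be its Proj, the canonical model, and let $\phi:\Mb_g\rat X$ be the natural birational map. Then $\Bir(M_g)=\Aut(X)$, and this group is finite because $M_g$ is of general type.

\begin{lem}\label{Survive}
Under $\phi$, the prime divisors of $X$ correspond to the interior divisors of $\Mb_g$ together with some of the divisors $D_i$ with $i\neq 1$.
\end{lem}
\begin{proof}
The map $\phi$ is defined by a big $\Q$-Cartier divisor on $\Mb_g$ with finitely generated section ring. By \cite[Lemma 1.6]{HK}, the map $\phi^{-1}$ contracts no divisor, and $\phi$ contracts each divisor in the stable base locus. In particular, it contracts $D_1$.

Let $M$ be the class in Lemma \ref{Known}(b), and put $b'=\min b_i'$. For small rational $\eta>0$, the difference
\[K-\eta(12\lambda-\delta)-\frac{2-\eta}{b'}M\]
is a nonnegative combination of $\lambda$ and boundary classes. So for each interior divisor $E$, the class $K$ is the sum of an ample class and an effective $\Q$-divisor not containing $E$. Thus $\phi$ does not contract $E$.
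\end{proof}

For a prime divisor $E$ of $X$, define
\[\tau(E)=\sup\{\ord_E(s)/k \mid k\geq 1,\ 0\neq s\in H^0(X,kK_X)\}.\]
The function $\tau$ is invariant under $\Aut(X)$.

\begin{lem}\label{Tau}
If $E$ is interior, then $\tau(E)\leq 13$. If $i\geq 2$ and $D_i$ is a divisor of $X$, then $\tau(D_i)>13$.
\end{lem}
\begin{proof}
On $M_g^\circ$, the divisor of a section of $kK$ has weight $13k$. The first claim therefore follows from \eqref{WeightOne}. For the second, let $D$ be the divisor of Lemma \ref{Known}(a), and write
\[K\sim_\Q\frac{13}{a}D+\sum_j\Big(\frac{13b_j}{a}-2\Big)\delta_j.\]
All coefficients are positive, and those of $\delta_j$ with $j\geq 2$ are at least $35/2$.
\end{proof}

\subsection{Excluding a reflection}
Let $U\subset\Mb_g$ be the set of curves which have no nontrivial automorphisms and lie on no $D_i$ with $i\geq 1$. By (F1) and (F2),
\[\Pic(U)=\Z\lambda\oplus\Z\delta_0,\qquad K_U=13\lambda-2\delta_0.\]
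The weight of a class on $U$ is its coefficient of $\lambda$.

\begin{lem}\label{Reflection}
Let $r$ be an automorphism of finite order of $\Pic(U)$ which fixes $K_U$ and preserves the set of effective classes. Then $r$ is the identity.
\end{lem}
\begin{proof}
Otherwise $r$ has eigenvalues $1$ and $-1$, and $r^2=1$. Since $K_U$ is primitive, the classes fixed by $r$ are its integer multiples. Hence there are integers $u,v$ with
\[\lambda+r(\lambda)=uK_U,\qquad \delta_0+r(\delta_0)=vK_U.\]
The equation $r(K_U)=K_U$ gives $13u-2v=2$, so $u=2t$ and $v=13t-1$ for some $t\in\Z$. Thus
\[w(r(\lambda))=26t-1,\qquad w(r(\delta_0))=13(13t-1).\]
As $r(\delta_0)$ is effective, we have $t\geq 1$.

Now let $a\lambda-b_0\delta_0$ be the restriction to $U$ of the class in Lemma \ref{Known}(a). Its image under $r$ has nonnegative weight, so
\[\frac{a}{b_0}\geq\frac{13(13t-1)}{26t-1}=\frac{13}{2}-\frac{13}{2(26t-1)}\geq\frac{156}{25}.\]
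This contradicts Lemma \ref{Known}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{NoMarks}]
Let $f\in\Aut(X)$. It permutes the set $\mathcal P$ of prime divisors of $X$ with $\tau\leq 13$. By Lemmas \ref{Survive} and \ref{Tau}, the set $\mathcal P$ consists of all interior divisors and possibly $D_0$.

Suppose that $D_0\in\mathcal P$. Then $\mathcal P$ is the set of prime divisors of $U$, so $f$ is an automorphism of $U$ in codimension one. Lemma \ref{Reflection} shows that it acts trivially on $\Pic(U)$. The image of $D_0$ then has weight zero, and so equals $D_0$ by \eqref{WeightOne}.

In either case $f$ permutes the interior divisors. It therefore restricts to a morphism from a large open set to $M_g^\circ$, and it is the identity by Lemma \ref{Extend}(b).
\end{proof}

\section{A factorization theorem for maps from $M_{g,n}$}\label{FactorSection}

We prove Theorem \ref{Factor} by restricting to the powers of a general curve. The following lemma is a variant of Kouvidakis's theorem \cite{Ko} that the diagonal of a symmetric product lies on the boundary of the effective cone.

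\begin{lem}\label{Config}
Let $L_1,\ldots,L_k$ be line bundles on a smooth projective curve $C$ of genus $g\geq 2$. Suppose that $L_1\boxtimes\cdots\boxtimes L_k$ has a nonzero rational section $s$ on $C^k$ with poles only along the diagonals. Then $\sum\deg L_i\geq 0$. If equality holds, then $s$ is unique up to a scalar.
\end{lem}
\begin{proof}
We use induction on $k$. If $s$ has no poles, as is automatic for $k=1$, then $s\in\bigotimes H^0(L_i)$ and each degree is nonnegative.

Otherwise we may assume that $s$ has a pole of order $e\geq 1$ along $\{x_1=x_2\}$. The normal bundle of this divisor is $\omega_C^{-1}$. So the leading coefficient of $s$ is a nonzero rational section of
\[(L_1\otimes L_2\otimes\omega_C^{-e})\boxtimes L_3\boxtimes\cdots\boxtimes L_k\]
on $C^{k-1}$, again with poles only along the diagonals. By induction, $\sum\deg L_i\geq e(2g-2)>0$.

Thus if $\sum\deg L_i=0$, no such section has a pole, every $L_i$ has degree zero, and $\bigotimes H^0(L_i)$ has dimension one.
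\end{proof}

\begin{proof}[Proof of Theorem \ref{Factor}]
We may assume $n\geq 1$. Let $\mathcal X\to M_g^\circ$ be the $n$-fold fiber power of the universal curve. It is smooth and birational to $M_{g,n}$, so we regard $f$ as a rational map on $\mathcal X$. By (F1), $\Pic(\mathcal X)$ is generated by $\lambda$, the relative canonical classes $\omega_i$ of the factors, and the diagonals $D_{ij}$. On a general fiber $C^n$ we can therefore write
\[M:=f^*L|_{C^n}=\sum_i a_i\omega_i+\sum_{i<j}c_{ij}D_{ij},\qquad a_i,c_{ij}\in\Z.\]
Put $c_{ji}=c_{ij}$. The section $s$ shows that $M\geq 0$.

\smallskip
\noindent\textbf{Step 1: an upper bound for $M$.}
Let $d=\dim Y$. As $f$ is dominant, pulling back forms gives a nonzero map $f^*K_Y\to\Omega^d_{\mathcal X}$, which stays nonzero on a general fiber. The exact sequence
\[0\to\mathcal O^{\oplus(3g-3)}\to\Omega_{\mathcal X}|_{C^n}\to\bigoplus_i\omega_i\to 0\]
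gives a filtration of $\Omega^d_{\mathcal X}|_{C^n}$ whose graded pieces are line bundles $\bigotimes_{i\in T}\omega_i$, with $T\subseteq\{1,\ldots,n\}$. The bundle $f^*K_Y|_{C^n}$ has a nonzero map to one of these, so $f^*K_Y|_{C^n}\leq\sum_{i=1}^n\omega_i$.

Since $K_Y-L$ is big, we have $(1+\eta)L\leq K_Y$ for some rational $\eta>0$. For general $C$ it follows that
\begin{equation}\label{Sandwich}
0\leq(1+\eta)M\leq\sum_{i=1}^n\omega_i.
\end{equation}

\smallskip
\noindent\textbf{Step 2: linear forms on the effective cone.}
For $T\subseteq\{1,\ldots,n\}$, put
\[\beta_T(M)=(2g-2)\sum_{i\in T}a_i+\sum_{i\in T,\ j\notin T}c_{ij},\]
and define $\beta_T$ by the same formula on all rational combinations of the $\omega_i$ and $D_{ij}$.

Fix general points $x_j\in C$ for $j\notin T$. On the resulting slice $C^T\subseteq C^n$, the class $M$ is a twist by diagonals of the external product of the bundles
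\[\omega_C^{a_i}\Big(\sum_{j\notin T}c_{ij}x_j\Big),\qquad i\in T.\]
Their degrees add up to $\beta_T(M)$. The same description holds for any integral class in place of $M$. So Lemma \ref{Config} shows that $\beta_T$ is nonnegative on every class that is $\geq 0$.

\smallskip
\noindent\textbf{Step 3: integrality.}
Since the $a_i$ are integers, the sets $I=\{i\mid a_i\leq 0\}$ and $J=\{i\mid a_i\geq 1\}$ are complementary. The inequality $\beta_I(M)\geq 0$ gives $\sum_{i\in I,j\in J}c_{ij}\geq 0$, and therefore
\[\beta_J(M)\geq(2g-2)|J|.\]
On the other hand, \eqref{Sandwich} gives $(1+\eta)\beta_J(M)\leq(2g-2)|J|$. Hence $J$ is empty, and $\sum a_i\leq 0$.

By Lemma \ref{Config}, any two nonzero sections of $kM$ are now proportional. Thus $(s/s')\circ f$ is constant on the general fiber of $\mathcal X\to M_g^\circ$, and so lies in $\C(M_g)$.
\end{proof}

\section{Calculations of canonical classes}\label{Calculations}

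To apply Theorem \ref{Factor}, we need divisors of the following kind.

\begin{defn}
A divisor $L$ on a model of $M_{h,m}$ \emph{separates moduli} if the ratios of sections of some positive multiple of $L$ generate a field containing $\C(M_h)$.
\end{defn}

\subsection{The case $m\geq 1$}
Fix $h\geq 3$ and a model $Z$ of $M_h$. Fix also a model $Y_1$ of $M_{h,1}$ on which the natural maps to $Z$ and $\Mb_{h,1}$ are morphisms, and write $\psi$ for the pullback of $\psi$ to $Y_1$. Given $m\geq 1$, let $Y$ be a model of $M_{h,m}$ on which the $m$ forgetful maps $p_i:Y\to Y_1$ are morphisms. Let $\pi:Y\to Z$ be the induced map.

The class $\sum p_i^*\psi$ is big, because $\psi$ is big, each $p_i$ is dominant, and $(p_1,\ldots,p_m)$ is generically injective.

\begin{lem}\label{Vertical}
There is a divisor $L_0$ on $Y$ with $L_0\geq\pi^*K_Z$ and $K_Y-L_0\geq\sum_i p_i^*\psi$.
\end{lem}
\begin{proof}
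Let $\mathcal F$ be the kernel of $T_Y\to\pi^*T_Z$, and put $L_0=-c_1(T_Y/\mathcal F)$. The injection $T_Y/\mathcal F\to\pi^*T_Z$ is generically an isomorphism, so $L_0\geq\pi^*K_Z$.

We have $K_Y-L_0=c_1(\mathcal F^\vee)$. Over a dense open set, evaluating relative differentials on vertical vector fields identifies $\bigotimes p_i^*\psi$ with $\det\mathcal F^\vee$. It suffices to show that this identification has no pole along any prime divisor $E\subset Y$.

Work near a general point of $E$. Let $z$ be a local equation of $E$, and let $\xi$ be a local section of $\mathcal F$. After extracting a root of $z$, the map $p_i$ lifts to the total space of a versal family of stable curves. Its dualizing sheaf has a local generator $\alpha=dx$ at a smooth point, or $\alpha=dx/x$ at a node, with $x$ holomorphic. It is enough to check that $\alpha(\xi)$ has no pole along $E$.

If $E$ dominates $Z$, then the curve is smooth without automorphisms, no root is needed, and $\alpha(\xi)=\xi(x)$ is regular. Otherwise some function pulled back from $Z$ has the form $z^eu$, with $e>0$ and $u$ a unit. Since $\xi$ kills this function, $\xi(z)/z=-\xi(u)/(eu)$ is regular. At a general point of $E$, the function $x$ is a rational power of $z$ times a unit on the root cover. Hence $\xi(x)/x$ is regular, and so is $\xi(x)$.
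\end{proof}

\begin{prop}\label{Marked}
\leavevmode
\begin{enumerate}[(a)]
\item If $h\geq 22$ and $m\geq 1$, then $L_0$ separates moduli and $K_Y-L_0$ is big.
\item Let $h\geq 3$, and let $H$ be a very ample divisor on $Z$. Then $\pi^*H$ separates moduli, and $K_Y-14\pi^*H$ is big for all sufficiently large $m$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (a) follows from Lemma \ref{Vertical}, since $K_Z$ is big by (F4).

For (b), the bigness of $\psi$ gives an integer $k>0$ such that the pullback of $14H-K_Z$ to $Y_1$ is $\leq k\psi$. Pulling back by each $p_i$ and averaging, we get $\pi^*(14H-K_Z)\leq\frac km\sum p_i^*\psi$. Lemma \ref{Vertical} now gives
\[K_Y-14\pi^*H\geq\Big(1-\frac km\Big)\sum_i p_i^*\psi,\]
which is big for $m>k$.
\end{proof}

\subsection{The case $m=0$: proof of Theorem \ref{Boundary}}
We use the following input.

\begin{thm}[Bakker--Grushevsky \cite{BG}]\label{Slope}
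The infimum of the numbers $s$ for which $s\lambda-\delta$ is pseudoeffective on $\Ms_h$ tends to zero as $h\to\infty$.
\end{thm}

This gives pluricanonical forms vanishing to high order along the boundary of the stack. To pass to a resolution of the coarse space we need estimates of Reid--Tai type, as in \cite{HM}, which are uniform in the genus.

If a linear map $\varphi$ of finite order has eigenvalues $e^{2\pi i\theta_j}$ with $0\leq\theta_j<1$, its \emph{age} is $\age(\varphi)=\sum\theta_j$. The age is additive in exact sequences, and $\age(\varphi^k)\leq k\age(\varphi)$ for $k\geq 1$.

\begin{lem}\label{Age}
Let $C$ be a smooth curve of genus $\gamma$, and let $P\subset C$ be a finite set with $2\gamma-2+|P|>0$. A nontrivial automorphism $\varphi$ of $C$ preserving $P$ acts on $H^1(T_C(-P))$ with age at least $(2\gamma-4+|P|)/2\pi$.
\end{lem}
\begin{proof}
The dual space $H^0(\omega_C^2(P))$ has dimension $3\gamma-3+|P|$, and $H^1(\omega_C^2(P))=0$. By the holomorphic Lefschetz formula, the trace of $\varphi$ on $H^0(\omega_C^2(P))$ is a sum over the fixed points. A fixed point with cotangent eigenvalue $\zeta$ contributes $\zeta/(1-\zeta)$ if it lies in $P$, and $\zeta^2/(1-\zeta)$ otherwise. The real parts are $-\frac12$ and $-\frac12-\operatorname{Re}\zeta$, so both are at most $\frac12$.

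There are at most $2\gamma+2$ fixed points, so the trace has real part at most $\gamma+1$. Therefore
\[2\pi\sum\theta_j\geq\sum(1-\cos 2\pi\theta_j)\geq 3\gamma-3+|P|-(\gamma+1).\qedhere\]
\end{proof}

For a stable curve $C$, let $\Def(C)$ be its Kuranishi space. The age of an automorphism of $C$ will mean its age on the tangent space $T_0\Def(C)$. There is an equivariant exact sequence
\begin{equation}\label{DefSeq}
0\to\bigoplus_v H^1(T_{C_v}(-P_v))\to T_0\Def(C)\to\bigoplus_x N_x\to 0.
\end{equation}
Here the $C_v$ are the components of the normalization, $P_v\subset C_v$ is the preimage of the nodes, and $N_x$ is the tensor product of the tangent lines to the two branches at the node $x$. The node $x$ persists along a smooth hypersurface $\{t_x=0\}$ with normal line $N_x$, and $\prod t_x$ is a local equation for $\delta$.

\begin{lem}\label{Node}
For each $A>0$ there is an integer $R(A)$ with the following property. Let $\varphi$ be an automorphism of age at most $A$ of a stable curve of any genus, and let $x$ be a node. Then for some $1\leq k\leq R(A)$, the automorphism $\varphi^k$ fixes $x$ and acts trivially on $N_x$.
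\end{lem}
\begin{proof}
Let $j$ be the size of the orbit of $x$. On the sum of the corresponding $j$ lines in \eqref{DefSeq}, the eigenvalues of $\varphi$ are all the $j$th roots of a single number. They contribute at least $(j-1)/2$ to the age, so $j\leq 2A+1$.

The automorphism $\varphi^{2j}$ fixes $x$ and both of its branches, and has age at most $2A(2A+1)$. Let $C_v$ contain one of these branches. If $\varphi^{2j}$ is nontrivial on $C_v$, then \eqref{DefSeq} and Lemma \ref{Age} bound $2g(C_v)-2+|P_v|$ in terms of $A$. By Hurwitz's bound, the order of $\varphi^{2j}$ on $C_v$ is at most $42$ times this number. So a bounded power of $\varphi^{2j}$ is trivial on both branches.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Boundary}]
Assume that $(h-2)/\pi\geq c+1$. Write
\[K_Y\sim_\Q p^*(13\lambda-2\delta)+\sum_{E\subseteq B}r_EE,\]
using the natural identification of the canonical bundles of $Y$ and $\Ms_h$ over $M_h^\circ$. Put $R=R(c+1)$ and $N=(c+1)R$, which do not depend on $h$. We claim that every component $E$ of $B$ satisfies
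\begin{equation}\label{Claim}
r_E+N\ord_E(p^*\delta)\geq c.
\end{equation}

Let $C$ be the stable curve corresponding to a general point of $E$, and let $z$ be a local equation of $E$ there. Near $[C]$ we have $\Mb_h=\Def(C)/\Aut(C)$. After extracting a root of $z$, the map $p$ lifts to $\Def(C)$, and one turn around $E$ changes the lift by an element $\varphi\in\Aut(C)$. We normalize orders of vanishing by $\ord_E z=1$.

For local coordinates $y_1,\ldots,y_{3h-3}$ on $\Def(C)$, the number $r_E$ is the order along $E$ of $\bigwedge dy_j$. The form $\bigwedge dy_j/y_j$ has at most a logarithmic pole, so
\[r_E+1\geq\sum_j\ord_E y_j.\]
If $y_j\circ\varphi=e^{2\pi i\theta_j}y_j$, then $\ord_Ey_j\equiv\theta_j\pmod\Z$. Choosing coordinates which diagonalize $\varphi$, we get
\begin{equation}\label{Disc}
r_E+1\geq\age(\varphi)\geq 0.
\end{equation}

\emph{Suppose that $C$ is smooth.} If $\varphi\neq 1$, then \eqref{Disc} and Lemma \ref{Age} give $r_E+1\geq(h-2)/\pi$. If $\varphi=1$, then all orders of vanishing are integers. As $E\subseteq B$, the lift maps $E$ into the fixed locus of some nontrivial $\varphi'\in\Aut(C)$. Choose coordinates diagonalizing $\varphi'$. Those with nontrivial eigenvalue vanish on $E$, and there are at least $\age(\varphi')\geq(h-2)/\pi$ of them. In both cases $r_E\geq c$, and \eqref{Claim} holds.

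\emph{Suppose that $C$ is singular.} We may assume $r_E<c$, so that $\age(\varphi)\leq c+1$ by \eqref{Disc}. Some $t_x$ vanishes along $E$. By Lemma \ref{Node}, there is $1\leq k\leq R$ such that $t_x\circ\varphi^k=ut_x$, where $u$ is a unit with $u(0)=1$. Comparing leading terms along $E$ shows that $k\ord_Et_x$ is an integer. Hence $\ord_E(p^*\delta)\geq\ord_Et_x\geq 1/R$. Since $r_E\geq-1$, this proves \eqref{Claim}.

Summing \eqref{Claim} over the components of $B$, we obtain
\[K_Y-cB-3p^*\lambda\geq p^*\big(10\lambda-(N+2)\delta\big).\]
For large $h$, the class $9\lambda-(N+2)\delta$ is pseudoeffective by Theorem \ref{Slope}. Since $\lambda$ is big, the right side is then big.
\end{proof}

\section{Finishing the proofs}\label{Finish}

\subsection{Birational automorphisms}

\begin{prop}\label{Dichotomy}
Let $g,h\geq 3$, and let $f:M_{g,n}\rat M_{h,m}$ be dominant. Suppose that the composite map to $M_h$ factors through $M_g$. Then either $f$ is forgetful, or $f$ itself factors through $M_g$.
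\end{prop}
\begin{proof}
Let $\bar f:M_g\rat M_h$ be the induced map. Let $C$ be very general and put $[C']=\bar f[C]$. Neither curve has nontrivial automorphisms, so $f$ restricts to a map $(f_1,\ldots,f_m):C^n\rat C'^m$. If this is constant, then $f$ factors through $M_g$.

Otherwise some $f_j$ depends on some coordinate $x_i$. Fixing general values of the other coordinates gives a nonconstant map $C\to C'$. The Jacobian of $C$ is simple, so $h=g$, and the map is an isomorphism by Riemann--Hurwitz. Thus $\bar f$ is the identity. Since $\Aut(C)$ is trivial, we also get $f_j(x_1,\ldots,x_n)=x_i$.

No component of $(f_1,\ldots,f_m)$ can now be constant, since $M_g$ cannot dominate $M_{g,1}$. So each component is a coordinate projection. These projections are distinct because $f$ is dominant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The group $S_n$ acts faithfully on $M_{g,n}$ for $g\geq 3$, and the case $n=0$ is Theorem \ref{NoMarks}. In all other cases, Proposition \ref{Marked} gives a model $Y$ of $M_{g,n}$ and a divisor $L$ which separates moduli, such that $K_Y-L$ is big.

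Let $f\in\Bir(M_{g,n})$. By Theorem \ref{Factor}, the composite of $f$ with the map to $M_g$ factors through $M_g$. Since $n\geq 1$, the birational map $f$ does not itself factor through $M_g$. By Proposition \ref{Dichotomy}, it is a permutation.
\end{proof}

\subsection{Dominant maps}
We first exclude sources of small genus.

\begin{lem}\label{SmallGenus}
Let $Y$ be a model of $M_{h,m}$ with $h\geq 3$. Suppose that $L$ separates moduli and $K_Y-3L$ is big. If there is a dominant map $f:M_{g,n}\rat Y$, then $g\geq 3$.
\end{lem}
\begin{proof}
Let $\Gamma$ be a general member of a covering family of curves in $Y$, and let $b$ be its geometric genus. If $\Gamma$ maps to a point $[C']\in M_h$, then it dominates $C'$, so $b\geq 3$. Otherwise $L\cdot\Gamma\geq 1$, so $2b-2\geq K_Y\cdot\Gamma>3$, and again $b\geq 3$.

If $g\leq 2$, it follows that $f$ contracts the fibers of the map forgetting a marking. By induction, $f$ factors through $M_{0,3}$, $M_{1,1}$, or $M_2$. This is impossible, since $\dim Y\geq 6$.
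\end{proof}

\begin{proof}[Proof of Theorem \ref{Dominant}]
Put $h_0=\max(h(14),22)$. It suffices to treat all pairs with $h\geq h_0$, and all sufficiently large $m$ for each fixed $h\geq 3$. Let $f:M_{g,n}\rat M_{h,m}$ be dominant.

\smallskip
\noindent\textbf{The case $h\geq h_0$.}
Take $p:Y\to\Mb_h$ and $B$ as in Theorem \ref{Boundary}. Since $\lambda$ is a line bundle on $M_h^\circ$, we can represent $p^*\lambda$ by a $\Q$-divisor whose coefficients outside $B$ are integers. Its round-up $L$ satisfies
\[p^*\lambda\leq L\leq p^*\lambda+B.\]
So $L$ is big and separates moduli. By Theorem \ref{Boundary}, the class $K_Y-3L$ is big, and hence so is $K_Y-L$.

Apply Lemma \ref{SmallGenus} and Theorem \ref{Factor} to the composite $M_{g,n}\rat Y$. They show that $g\geq 3$, and that this composite factors through a dominant map $\bar f:M_g\rat Y$. In particular $g\geq h\geq 22$. As $14B\leq K_Y$, Lemma \ref{Thirteen} gives
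\[14\,w(\bar f^*B)\leq w(\bar f^*K_Y)\leq 13.\]
By \eqref{WeightOne}, the effective divisor $\bar f^*B$ is zero. Thus $\bar f$ maps a large open set into $M_h^\circ$, and Lemma \ref{Extend}(b) shows that $g=h$ and $\bar f$ is the identity.

This settles the case $m=0$. If $m\geq 1$, then $f$ cannot factor through $M_g$ for dimension reasons, so it is forgetful by Proposition \ref{Dichotomy}.

\smallskip
\noindent\textbf{The case of large $m$.}
Assume that $m\geq 57$ and that $K_Y-14L$ is big, where $Y$ and $L=\pi^*H$ are as in Proposition \ref{Marked}(b). Lemma \ref{SmallGenus} gives $g\geq 3$. By Theorem \ref{Factor} and Proposition \ref{Dichotomy}, either $f$ is forgetful or it factors through a dominant map $f':M_g\rat Y$.

In the second case $3g\geq 3h+m$, so $g\geq 22$. A general member of $|H|$ pulls back to a nonzero effective divisor on $M_g^\circ$. Then \eqref{WeightOne} gives $w(f'^*K_Y)\geq 14\,w(f'^*L)\geq 14$, which contradicts Lemma \ref{Thirteen}.
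\end{proof}

\subsection{Level structures}

\begin{proof}[Proof of Theorem \ref{Level}]
Let $g\geq\max(h(53),6)$. Let $q:M_g[\ell]\to M_g$ be the natural map, whose deck group is $\mathrm{Sp}_{2g}(\Z/\ell)$, and put $W=q^{-1}(M_g^\circ)$. The complement of $W$ has codimension at least two, and $K_W=13\lambda$.

For $g\geq 5$ and $4\nmid\ell$, Putman \cite{Pu} shows that the Picard group of the orbifold $M_g[\ell]$ is infinite cyclic modulo torsion, and that $\lambda$ is $1$ or $4$ times a generator. So a divisor $D$ on $W$ has class $w(D)\lambda$ modulo torsion, with $w(D)\in\frac14\Z$. If $D$ is effective and nonzero, then so is $q_*D$, and \eqref{WeightOne} gives $w(D)>0$. Hence $w(D)\geq\frac14$.

Let $f\in\Bir(M_g[\ell])$, and take $Y$ and $B$ as in Theorem \ref{Boundary} with $h=g$. The map $qf:W\rat Y$ is dominant and generically finite, so
\[53\,(qf)^*B\leq(qf)^*K_Y\leq K_W.\]
Thus $(qf)^*B$ has weight at most $13/53<1/4$, and is therefore zero. So $qf$ is a morphism to $M_g^\circ$ outside of codimension two. By Lemma \ref{Extend}(a), it lifts to a holomorphic map $F:\T_g\to\T_g$, which we may choose to be a lift of $f$.

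In the same way, $f^{-1}$ has a lift $F'$. The composites $FF'$ and $F'F$ lift the identity of $M_g[\ell]$, so they are deck transformations, and $F$ is biholomorphic. By Royden's theorem \cite{Ro}, every biholomorphism of $\T_g$ is a mapping class. Hence $f$ is a deck transformation of $q$.
\end{proof}

\end{document}
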